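\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\R{\mathbf{R}}\def\C{\mathbf{C}}
\def\A{\mathbf{A}}\def\F{\mathbf{F}}\def\G{\mathbf{G}}\def\HH{\mathbf{H}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}
\def\PGSp{\mathrm{PGSp}}\def\SO{\mathrm{SO}}\def\OO{\mathrm{O}}\def\PGSO{\mathrm{PGSO}}
\def\Spin{\mathrm{Spin}}\def\Std{\mathrm{Std}}\def\Sh{\mathrm{Sh}}\def\Hom{\mathrm{Hom}}
\def\diag{\mathrm{diag}}\def\gr{\mathrm{gr}}
\def\fn{\mathfrak{n}}\def\fp{\mathfrak{p}}\def\fs{\mathfrak{s}}\def\fh{\mathfrak{h}}
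\def\cL{\mathcal{L}}\def\cE{\mathcal{E}}\def\cK{\mathcal{K}}\def\cP{\mathcal{P}}
\def\cZ{\mathcal{Z}}\def\cT{\mathcal{T}}\def\cS{\mathcal{S}}

\title{Algebraic cycles and poles of Spin $L$-functions of $\mathbf{PGSp}_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\PGSp_8$ whose archimedean component is the discrete series of Hodge type $(5,5)$ and whose finite components are generic and almost all tempered. We prove that the Spin $L$-function of $\Pi$ has a pole at $s=1$ if and only if $\Pi$ pairs non-trivially with a cycle of codimension five in the Siegel variety of genus four, namely the product of a Siegel threefold and a Hilbert modular surface. This gives the algebraic classes which the Tate conjecture attaches to these poles. Nothing is assumed about Fourier coefficients or archimedean integrals.
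\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we find the algebraic cycles which, according to Tate, should be responsible for poles of Spin $L$-functions in the middle cohomology of Siegel varieties of genus four. We detect them by combining two theta correspondences with the triality automorphism of $\PGSO_8$.

\subsection{Motivation}

Let $\G=\GSp_8$ and let $\Sh_\G$ be the associated Siegel variety, of dimension $10$. Let $V^\lambda$ be the algebraic representation of $\PGSp_8$ of highest weight $\lambda=(\lambda_1\geq\lambda_2\geq\lambda_3\geq\lambda_4\geq0)$. Throughout the paper we assume that
\begin{equation}\label{eq:weight}
\lambda_1+\lambda_4=\lambda_2+\lambda_3,
\end{equation}
which is the case for constant coefficients. One member $\Pi^{5,5}_\infty$ of the discrete series $L$-packet of $V^\lambda$ then accounts for the Hodge type $(5,5)$ in $H^{10}(\Sh_\G,V^\lambda)$.

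Let $\Pi=\Pi_\infty^{5,5}\otimes\Pi_f$ be a cuspidal automorphic representation of $\PGSp_8(\A)$. The $L$-function of the motive cut out by $\Pi_f$ in $H^{10}(\Sh_\G,V^\lambda(5))$ is expected to be the degree $16$ Euler product $L(s,\Pi,\Spin)$ or, if $\Pi$ is endoscopic, the factor of it which carries the Hodge type $(5,5)$. Only this factor should have a pole at $s=1$. The conjectures of \cite{Tate} therefore make the following prediction.

\begin{conjecture}[Tate]\label{conj}
If $L(s,\Pi,\Spin)$ has a pole at $s=1$, then some algebraic class in $H^{10}(\Sh_\G,V^\lambda(5))$, defined over $\Q$, pairs non-trivially with the cohomology of $\Pi$.
\end{conjecture}

Statements of this kind go back to the work of Harder, Langlands and Rapoport on Hilbert modular surfaces \cite{HLR}. They have been studied for Hilbert modular fourfolds by Ramakrishnan \cite{Ram2} and for $\GSp_4\times\GL_2$ by Lemma \cite{Lem}. The work closest to ours is that of Cauchi, Lemma and Rodrigues Jacinto \cite{CLR} in genus three. There the pole signals a lift from $G_2$ and the cycle is a Hilbert modular threefold. Using the integral representation of Pollack and Shah \cite{PS}, they show that its class is non-zero provided that the ramified and archimedean part of a zeta integral does not vanish on a cohomological vector.

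In genus four, the stabilizer of a non-isotropic vector in the Spin representation of $\Spin_9$ is a copy of $\Spin_7$, which acts on the standard representation as the sum of its own Spin representation and a line. So a pole should signal a lift from $\PGSp_6$. Lifts of this kind are built from theta correspondences and triality, as in the work of Chenevier and Gan \cite{CG}. We know of no earlier result on the corresponding cycles.

\subsection{Main results}

For a real quadratic \'etale algebra $F$ over $\Q$, possibly $\Q\times\Q$, put
\[
\HH_F=\{(h_1,h_2)\in\GSp_4\times\mathrm{Res}_{F/\Q}\GL_2 \;:\; \nu(h_1)=\det h_2\}\subset\G,
\]
where $\nu$ is the similitude character. The Shimura variety of $\HH_F$ has dimension $3+2=5$. Together with an $\HH_F$-invariant vector $v\in V^\lambda$, it defines at each level an algebraic class $\cZ_{F,v}\in H^{10}(\Sh_\G,V^\lambda(5))$, rational over $\Q$. We consider the cuspidal automorphic representations $\Pi$ of $\PGSp_8(\A)$ with the following properties.
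\begin{itemize}
\item[\textbf{(DS)}] $\Pi_\infty=\Pi_\infty^{5,5}$.
\item[\textbf{(Gen)}] $\Pi_p$ is generic for every prime $p$ and tempered for almost every $p$.
\end{itemize}
Each $\varphi_f\in\Pi_f$ gives a compactly supported class $[\omega_{\varphi_f}]$ of degree $10$. Let $S$ be a finite set of places outside which $\Pi$ is unramified and tempered.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro1}
Assume \textbf{(DS)} and \textbf{(Gen)}. Then $L^S(s,\Pi,\Spin)$ has a pole at $s=1$ if and only if
\[
\langle\cZ_{F,v},[\omega_{\varphi_f}]\rangle\neq0
\]
for some real $F$, some $v$ and some $\varphi_f$. In particular, Conjecture \ref{conj} holds for $\Pi$.
\end{theorem}

\begin{remark}
This is the existence half of the Tate conjecture, and it holds with multiplicities (Corollary \ref{cor:mult}). We give no upper bound for the space of $\ell$-adic Tate classes. Nor do we treat the weights with $\lambda_1=\lambda_2+\lambda_3+\lambda_4+2$, for which a different discrete series contributes to the Hodge type $(5,5)$.
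\end{remark}

\begin{remark}
The representation $\Pi^{5,5}_\infty$ is not generic, so integrals which unfold to the Whittaker model say nothing about the periods of $\Pi$. If $\Pi$ has level one and is tempered, then \textbf{(Gen)} is automatic. For constant coefficients, the proof shows that a pole comes from a cusp form on $\Sp_6$ of infinitesimal character $(5,2,1)$.
\end{remark}

Two further results enter the proof. The first says that the cohomological vectors are test vectors for all invariant functionals at once. Multiplicity one is not available here, because $\HH_F$ is not a spherical subgroup. We allow $F$ to be imaginary in this statement.

\begin{theorem}[Theorem \ref{thm:local}]\label{intro2}
Let $\ell$ be a non-zero $\HH_F(\R)$-invariant functional on $\Pi^{5,5}_\infty$. Then $F$ is real, and $\ell$ is non-zero on one of the vectors which compute the pairings with the classes $\cZ_{F,v}$.
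\end{theorem}

The second produces the algebra $F$.

\begin{theorem}[Theorem \ref{thm:fourier}]\label{intro3}
Let $\pi$ be a cuspidal automorphic representation of $\Sp_6(\A)$ which is generic at every finite place. Assume that $\pi_\infty$ is a discrete series which is not generic, holomorphic or antiholomorphic. Then $\pi$ has a non-zero Fourier coefficient of type $(4\,2)$.
\end{theorem}

\subsection{Overview of the proofs}

Suppose that $L^S(s,\Pi,\Spin)$ has a pole. An Eisenstein series on $E_6$ shows that $\Pi$ has a non-zero theta lift $\sigma$ to $\PGSO_8$ (Proposition \ref{prop:E6}). Triality turns $\sigma$ into a representation $\sigma'$ whose standard $L$-function has a pole, so $\sigma'$ lifts to a cuspidal representation $\pi$ of $\Sp_6$. We then travel back along this chain. A Fourier coefficient of type $(4\,2)$ of $\pi$ is a Bessel period of $\sigma'$, hence a Shalika period of $\sigma$, hence an $\HH_F$-period of $\Pi$. Theorem \ref{intro3} provides the coefficient, and Theorem \ref{intro2} converts the period into a cycle class.

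For Theorem \ref{intro2}, we express the coinvariants of $\Pi^{5,5}_\infty$ through a Koszul complex on a flag variety of $\GL_4$ and apply a weight argument of Teleman \cite{Tel}. This reduces us to the minimal $K$-type. There we use Cartan products, as was done by Sun \cite{Sun} and in \cite[\S4]{CLR}. For Theorem \ref{intro3}, the main point is that $\pi$ has a Fourier coefficient indexed by an isotropic ternary form. We deduce this from the local-global principle for Whittaker coefficients on $\SL_2$.

\subsection{Structure of the manuscript}

Section \ref{sec:prelim} fixes notation. The classes $\cZ_{F,v}$ are constructed in Section \ref{sec:class}. In Section \ref{sec:pairing} we prove Theorem \ref{intro2} and compute the pairing. Section \ref{sec:fourier} contains the proof of Theorem \ref{intro3}, and Section \ref{sec:theta} the transfer of periods. Theorem \ref{intro1} is proved in Section \ref{sec:end}.

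\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic groups and periods}\label{ss:groups}

We write $[L]=L(\Q)\backslash L(\A)$ and we let $\psi$ be the standard character of $\Q\backslash\A$. Let $W$ be the symplectic space of dimension $8$ over $\Q$, so that $\G=\GSp(W)$, and let $Z$ be the centre of $\G$.

For any quadratic \'etale algebra $F$, let $\GL_{2,F}^*\subset\mathrm{Res}_{F/\Q}\GL_2$ be the subgroup of elements with determinant in $\G_m$. It acts on $F^2$ by similitudes of the form $\mathrm{tr}_{F/\Q}\circ\det$, and is thus a subgroup of $\GSp_4$. Under the isomorphism $\PGSp_4\simeq\SO_5$, the groups $\GL^*_{2,F}/\G_m$ are, up to rational conjugacy, the special orthogonal groups of the non-degenerate hyperplanes. We put $\HH_F=\GSp_4\times_{\G_m}\GL_{2,F}^*\subset\G$. We call $F$ real if $F\otimes\R=\R\times\R$ and imaginary otherwise. For a cusp form $\varphi$ on $\PGSp_8(\A)$, set
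\[
\cP_F(\varphi)=\int_{Z(\A)\HH_F(\Q)\backslash\HH_F(\A)}\varphi(h)\,dh.
\]

\subsection{Lie algebras and discrete series}\label{ss:lie}

Choose a maximal compact subgroup of $\Sp_8(\R)$ which contains one of $(\HH_F\cap\Sp_8)(\R)$. Let $K\supset M$ be the complexifications of these two compact groups. We can write $W_\C=E\oplus E^*$ with $K=\GL(E)$, and the Cartan decomposition is
\[
\mathfrak{sp}(W_\C)=\mathfrak{gl}(E)\oplus\fp,\qquad \fp=S^2E\oplus S^2E^*.
\]
We identify $\fp$ with its dual. Let $\fh$ be the complex Lie algebra of $\HH_F\cap\Sp_8$ and let $\fs=\fh\cap\fp$. The two factors of $\HH_F$ give a decomposition $E=A\oplus B$ into planes.
\begin{itemize}
\item If $F$ is real, then $B=B_1\oplus B_2$ is a sum of two lines and $M=\GL(A)\times\GL(B_1)\times\GL(B_2)$. We have $\fs=\fs^+\oplus\fs^-$, where $\fs^+=S^2A\oplus S^2B_1\oplus S^2B_2$ and $\fs^-\subset S^2E^*$ is its dual.
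\item If $F$ is imaginary, then $M=\GL(A)\times\SL(B)$ and $\fs=S^2A\oplus S^2A^*\oplus\mathfrak{d}$, where $\mathfrak d$ is the graph of an $\SL(B)$-isomorphism $S^2B\to S^2B^*$.
\end{itemize}

Put $y=\lambda+(4,3,2,1)$. We denote by $\Pi_\infty^{5,5}$ the discrete series of $\PGSp_8(\R)$ whose restriction to $\Sp_8(\R)$ is the sum of the discrete series with Harish-Chandra parameters
\[
(y_1,y_4,-y_3,-y_2)\quad\text{and}\quad(y_2,y_3,-y_4,-y_1).
\]
The two summands are contragredient to each other. They are exchanged by every element of negative similitude, and $\HH_F(\R)$ contains such elements.

\subsection{Standard $L$-functions}

\begin{lemma}\label{lem:nonzero}
Let $\pi$ be a cuspidal automorphic representation of a split group $\Sp_{2n}$ or $\SO_{2n}$, tempered at almost all primes. For $S$ large, $L^S(s,\pi,\Std)$ is meromorphic and has no zero at $s=1$.
\end{lemma}

\begin{proof}
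By \cite{CFK}, $\pi$ has a weak functorial lift to a general linear group. The Satake parameters of the lift have eigenvalues of absolute value one, so its cuspidal support consists of unitary representations. Their $L$-functions do not vanish at $s=1$ by \cite{JS}.
\end{proof}

\section{Construction of the motivic class}\label{sec:class}

We first exhibit enough invariant vectors in $V^\lambda$, and then attach a class to each of them.

\subsection{Branching laws}\label{ss:branching}

Let $Q$ be the variety of flags $x=(E_1\subset E_2)$ in $E$, with $\dim E_i=i$. We identify $x$ with the isotropic flag
\[
E_1\subset E_1\oplus E_2^\perp\subset E_2\oplus E_2^\perp
\]
of $W_\C$, where $E_i^\perp\subset E^*$ is the annihilator. This makes $Q$ a closed $K$-orbit in the variety $X$ of isotropic flags of dimensions $(1,3,4)$. Let $\cL_x\subset V^\lambda$ be the subspace killed by the nilradical of the stabilizer of $x$. The $\cL_x$ form a $K$-equivariant bundle $\cL$ on $Q$. In a basis of $E$ adapted to $x$, the weights of $\cL_x$ are
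\begin{equation}\label{eq:Lweights}
(\lambda_1,\lambda_4,-a,-b),\qquad a+b=\lambda_2+\lambda_3,\quad \lambda_3\leq a,b\leq\lambda_2.
\end{equation}
As $V^\lambda$ is self-dual, each $v\in V^\lambda$ restricts to a section $r(v)\in H^0(Q,\cL^*)$.

\begin{lemma}\label{lem:branching}
If $F$ is real, the image of $(V^\lambda)^{\HH_F}$ under $r$ has dimension at least $\lambda_2-\lambda_3+1$.
\end{lemma}

\begin{proof}
We work over $\C$. By the Borel--Weil theorem, $V^\lambda$ is the space of regular functions of a basis $(z_1,\dots,z_4)$ of a variable Lagrangian which have degree $\lambda_i$ in $z_i$ and are unchanged when a multiple of $z_i$ is added to $z_j$, for $i<j$. For $i=1,2$, let $\alpha_i$ be the symplectic form of $B_i\oplus B_i^*$, extended by zero to $W_\C$. The functions
\[
f_i=\alpha_i(z_1,z_2),\qquad f_3=\big(\alpha_1(z_1,\cdot)\wedge\alpha_2\big)(z_1,z_2,z_3),\qquad f_4=(\alpha_1\wedge\alpha_2)(z_1,z_2,z_3,z_4)
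\]
are $\fh$-invariant, of degrees $(1,1,0,0)$, $(2,1,1,0)$ and $(1,1,1,1)$. By \eqref{eq:weight}, the products
\begin{equation}\label{eq:monomials}
f_1^if_2^jf_3^{\lambda_3-\lambda_4}f_4^{\lambda_4},\qquad i+j=\lambda_2-\lambda_3,
\end{equation}
belong to $(V^\lambda)^{\HH_F}$.

A function in the kernel of $r$ vanishes on the bases $(u,\xi,\xi',w)$, where $u$ spans $E_1$, the vectors $u,w$ span $E_2$, and $\xi,\xi'$ span $E_2^\perp$. Let subscripts denote coordinates along $B_i$ and $B_i^*$. On such a basis we have, up to non-zero constants,
\[
f_i=u_i\xi_i,\qquad f_3=u_1u_2(\xi_1\xi_2'-\xi_2\xi_1'),\qquad f_4=(u_1w_2-u_2w_1)(\xi_1\xi_2'-\xi_2\xi_1').
\]
The eight coordinates which appear can be chosen freely, as one sees by taking $E_2$ to be the graph of a map $A\to B$. So the restrictions of the functions \eqref{eq:monomials} are linearly independent.
\end{proof}

\subsection{The motivic class}

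Let $F$ be real and let $U\subset\G(\A_f)$ be a neat compact open subgroup. There is a finite morphism over $\Q$, of codimension $5$,
\[
\iota:\Sh_{\HH_F}(U\cap\HH_F(\A_f))\longrightarrow\Sh_\G(U).
\]
We follow \cite[\S3.3]{CLR}. By \cite{Anc}, the local system $V^\lambda$ comes from a relative Chow motive, cut out in a power of the universal abelian scheme. By \cite{Tor}, a rational vector $v\in(V^\lambda)^{\HH_F}$ gives a morphism from the unit motive to the pullback of this motive by $\iota$. Its Gysin image is an algebraic cycle defined over $\Q$. We denote the Betti class of this cycle by
\[
\cZ_{F,v}\in H^{10}(\Sh_\G(U),V^\lambda(5)).
\]
If $\lambda=0$ and $v=1$, this is the class of the cycle $\iota_*[\Sh_{\HH_F}]$.

\section{The differential form and its pairing with the motivic class}\label{sec:pairing}

This section shows that the classes $\cZ_{F,v}$ detect every representation with a non-zero period $\cP_F$.

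\subsection{Test vectors}\label{ss:test}

The Lie algebra of the stabilizer of $x\in Q$ meets $\fp$ in
\[
\fn_x=\fn_x^+\oplus\fn_x^-,\qquad \fn_x^+=E_1\cdot E+S^2E_2,\qquad \fn_x^-=E_2^\perp\cdot E_1^\perp.
\]
Both summands have dimension $5$. The normal bundle of $Q$ in $X$ is $\fp/\fn=\fn^*$. Put $\cE=(\cL\otimes\det\fn)^*$.

The bundle $\cL^*$ extends to a homogeneous bundle on $X$. By the geometric construction of the discrete series \cite{HMSW}, the local cohomology group $D=H^{10}_Q(X,\cL^*)$ is the Harish-Chandra module of one of the two summands of $\Pi_\infty^{5,5}$. Its minimal $K$-type is $\tau=H^0(Q,\cE)$.

The corresponding local cohomology sheaf is filtered by the order of the pole along $Q$, with graded pieces $\cE\otimes S^n\fn^*$. We have
\begin{equation}\label{eq:acyclic}
H^i(Q,\cE\otimes S^n\fn^*)=0\qquad(i>0,\ n\geq0).
\end{equation}
Indeed, $\cL^*$ is the derived direct image of a nef line bundle $\widetilde\cL^*$ on the full flag variety $\widetilde Q$ of $E$. The total space of $\fn$ over $\widetilde Q$ is projective over the affine space $\fp$. On it, $\widetilde\cL^*\otimes\det\fn^*$ is the product of the canonical bundle and the relatively ample bundle $\widetilde\cL^*\otimes\omega_{\widetilde Q}^{-1}$. So \eqref{eq:acyclic} follows from the relative Kodaira vanishing theorem. Hence $D$ has a $K$-stable filtration with
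\[
\gr_nD=H^0(Q,\cE\otimes S^n\fn^*),
\]
and $\fp$ acts on $\gr D$ through the map $\fp\to\fn^*$.

An element $Y\in\bigwedge^{10}\fp$ restricts to a section $r(Y)$ of $\det\fn^*$. Multiplication of sections, which is the Cartan product, defines a non-zero map
\[
\omega\in\Hom_K\big({\textstyle\bigwedge^{10}}\fp\otimes V^\lambda,D\big),\qquad \omega(Y\otimes v)=r(Y)\,r(v)\in\tau.
\]
This space of homomorphisms is a line and is the relative Lie algebra cohomology of $D\otimes V^\lambda$ \cite[Theorem II.5.3]{BW}. When $F$ is real, we fix a generator $X_0$ of $\bigwedge^{10}\fs$.

\subsection{Restriction to $\HH_F$}

\begin{theorem}\label{thm:local}
Let $\ell:D\to\C$ be a non-zero linear form invariant under $(\fh,M)$. Then $F$ is real, and $\ell(\omega(X_0\otimes v))\neq0$ for some $v\in(V^\lambda)^{\HH_F}$.
\end{theorem}

For $n\geq0$, consider the Koszul complex of the map $\fs\to\fn^*$,
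\[
\cK_n=\Big(\cdots\to\cE\otimes{\textstyle\bigwedge^2}\fs\otimes S^{n-2}\fn^*\to\cE\otimes\fs\otimes S^{n-1}\fn^*\to\cE\otimes S^n\fn^*\Big),
\]
with the last term in degree $0$. By \eqref{eq:acyclic}, we have
\begin{equation}\label{eq:koszul}
\mathbb{H}^0(Q,\cK_n)=\gr_nD\,/\,\fs\cdot\gr_{n-1}D.
\end{equation}
We compute the $M$-invariants by stratifying $Q$.

Let $\beta:\G_m\to M$ be a cocharacter and let $P_\beta\subset M$ be the parabolic subgroup whose Lie algebra is the sum of the weight spaces of weight $\geq0$. Let $Y_0$ be an open subset of a component of the fixed locus of $\beta$ in $Q$, and put
\[
Y=\{x\in Q:\lim_{t\to0}\beta(t)x\in Y_0\}.
\]
Assume that $Y$ is stable under $P_\beta$ and that $M\times^{P_\beta}Y$ maps isomorphically onto a locally closed subvariety $\cS$ of $Q$. At $x\in Y_0$, the variety $Y$ is tangent to all directions of weight $\geq0$. So the weights on the conormal space of $\cS$ are positive, and we let $c$ be their sum. For a representation $R$ of $\G_m$, write $|R|$ for the sum of its positive weights, counted with multiplicity. The next lemma adapts the argument of \cite[\S2]{Tel}.

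\begin{lemma}\label{lem:stratum}
Suppose that, for every $x\in Y_0$,
\begin{enumerate}
\item the weights of $\beta$ on $\cL_x$ are $\geq0$;
\item no non-zero vector of negative weight in $\fn_x$ is orthogonal to $\fs$;
\item $|\fs|<|\fn_x|+c$.
\end{enumerate}
Then the hypercohomology of $\cK_n$ with supports in $\cS$ has no $M$-invariants.
\end{lemma}

\begin{proof}
Let $R'$ and $R''$ be the kernel and the cokernel of $\fs\to\fn_x^*$. The cohomology of the fibre of $\cK_n$ at $x$ is $\bigoplus_j\cE_x\otimes\bigwedge^jR'\otimes S^{n-j}R''$. By (2), $R''$ has no positive weight and $|R'|=|\fs|-|\fn_x^*|$. By (1), the weights of $\cE_x$ are at most $|\fn_x^*|-|\fn_x|$. So all weights on the cohomology of the fibre are at most $|\fs|-|\fn_x|$, which is less than $c$.

Let $\mathcal N$ be the normal bundle of $\cS$. Up to a shift, the local cohomology of $\cK_n$ along $\cS$ has an exhaustive filtration with graded pieces
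\[
\mathcal G_k=\cK_n|_\cS\otimes\det\mathcal N\otimes S^k\mathcal N.
\]
We have just seen that the fibres of $\mathcal G_k$ on $Y_0$ have cohomology of negative weights only. The map $Y\to Y_0$ is an affine bundle, and the ideal of $Y_0$ has negative weights. Filtering by the powers of this ideal, which is a finite process in each weight, we find that $\mathbb H^*(Y,\mathcal G_k)$ has only negative weights.

Finally, $\mathbb H^*(\cS,\mathcal G_k)^M$ is computed by the cohomology of $P_\beta$ with values in $\mathbb H^*(Y,\mathcal G_k)$. This vanishes, because $\beta$ is central in a Levi subgroup of $P_\beta$ and has negative weights on the dual of the nilradical.
\end{proof}

\begin{proposition}\label{prop:koszul}
We have $\mathbb H^*(Q,\cK_n)^M=0$ for all $n\geq1$ if $F$ is real, and for all $n\geq0$ if $F$ is imaginary.
\end{proposition}

\begin{proof}
For $x\in Q$, let $u$ span $E_1$. Let $C\subset E$ be the span of the components of $u$ in the decomposition $A\oplus B_1\oplus B_2$ if $F$ is real, and in $A\oplus B$ if $F$ is imaginary. Choose a complement $C'$ of $C$ compatible with the same decomposition.

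We stratify $Q$ according to which components of $u$ are non-zero and to the conditions in the first column of the table below. For each stratum $\cS$, we take for $Y$ the set of its points with a given $C$. This is of the form considered above, for the cocharacter $\beta$ of the second column. The third column lists the weights $(\beta_1,\dots,\beta_4)$ on a basis adapted to a point $x\in Y_0$.

\begin{center}\small
\begin{tabular}{c|l|l|c|c|c}
 & stratum & weights of $\beta$ & $(\beta_1,\dots,\beta_4)$ & $|\fn_x|$ & $|\fs|$\\ \hline
1 & $\dim C=1$, not in rows 2, 3 & $1$ on $C$, $0$ on $C'$ & $(1,0,0,0)$ & $5$ & $\leq3$\\
2 & $F$ imag., $C\subset B$, $E_2\subset C+A$ & $1,0,-1$ on $C,A,C'\cap B$ & $(1,0,0,-1)$ & $8$ & $2$\\
3 & $F$ imag., $C\subset B$, $E_2\not\subset C+A$ & $1,0,-1$ on $C,A,C'\cap B$ & $(1,-1,0,0)$ & $6$ & $2$\\
4 & $\dim C=2$, $E_2=C$ & $1$ on $C$, $-1$ on $C'$ & $(1,1,-1,-1)$ & $12$ & $\leq10$\\
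5 & $\dim C=2$, $E_2\neq C$ & $1$ on $C$, $-1$ on $C'$ & $(1,-1,1,-1)$ & $8$ & $6+c$\\
6 & $\dim C=3$, $E_2\subset C$ & $0$ on $C$, $-1$ on $C'$ & $(0,0,0,-1)$ & $4$ & $3$
\end{tabular}
\end{center}

The column $|\fn_x|$ is read from the weights of $\fn_x$, which are
\[
2\beta_1,\ \beta_1+\beta_2,\ \beta_1+\beta_3,\ \beta_1+\beta_4,\ 2\beta_2;\qquad -\beta_2-\beta_3,\ -\beta_2-\beta_4,\ -2\beta_3,\ -\beta_3-\beta_4,\ -2\beta_4.
\]
In row 5, the conormal weights are all equal to $2$. The codimension is $0$ if $F$ is imaginary, $1$ if $F$ is real and $C\neq B$, and $2$ if $C=B$. In these three cases $|\fs|$ equals $6$, $8$ and $10$. Thus condition (3) of Lemma \ref{lem:stratum} holds in every row. Condition (1) follows from \eqref{eq:Lweights}; in row 5 the smallest weight is $(\lambda_1-\lambda_2)+(\lambda_3-\lambda_4)$.

We check condition (2). Note that the square of a non-zero vector of $E$ or $E^*$ is never orthogonal to $\fs$. In rows 1, 2 and 4 there is no negative weight. In row 3 the negative part of $\fn_x$ is spanned by a square. In row 6 it is spanned by $u\cdot a'$, where $a'$ spans $C'\subset A$. This vector is not orthogonal to $S^2A^*$, because $u$ has a non-zero component in $A$.

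In row 5 the negative part is spanned by $w^2$ and $\xi^2$, where $w$ spans $E_2\cap C'$ and $\xi$ spans $(E_2+C')^\perp$. If $F$ is real, these two vectors are detected separately by $\fs^-$ and $\fs^+$. If $F$ is imaginary, then $\xi$ is non-zero on $A$, since it is non-zero on $C$ and kills $u$. So $S^2A$ detects $\xi^2$ and is orthogonal to $w^2$, and (2) holds again.

The strata can be ordered so that each initial union is closed. If $F$ is imaginary they cover $Q$, and Lemma \ref{lem:stratum} gives the result. If $F$ is real, there remains the open set $Q^\circ$ where $\dim C=3$ and $E_2\not\subset C$. There $u$ has non-zero components in $B_1$ and $B_2$, and $E_2$ projects isomorphically onto $A$. It follows that the projection
\begin{equation}\label{eq:iso}
\fn_x^+=u\cdot E+S^2E_2\longrightarrow\fs^+
\end{equation}
is onto, and hence bijective. Now $\cK_n$ is the sum, over $m+m'=n$, of the complexes $\cE\otimes\cK_m^+\otimes\cK_{m'}^-$, where $\cK^\pm$ is the Koszul complex of $\fs^\mp\to(\fn^\pm)^*$. The centre of $K$ lies in $M$ and acts trivially on $Q$. By \eqref{eq:weight} it acts trivially on $\cE$ as well. So only the term with $m=m'$ can have invariants. If $n\geq1$, then $m\geq1$ in this term, and $\cK_m^+$ is exact on $Q^\circ$ by \eqref{eq:iso}.
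\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $n$ be the first step of the filtration of $D$ on which $\ell$ is non-zero. Then $\ell$ induces a non-zero $M$-invariant form on the space \eqref{eq:koszul}. By Proposition \ref{prop:koszul}, $F$ is real and $n=0$. So $\ell$ is non-zero on $\tau^M$.

The dual of $\tau$ has highest weight $(\lambda_1+5,\lambda_4+1,-\lambda_3-3,-\lambda_2-3)$. By the branching rule for $\GL_4\supset\GL_3\supset\GL_2$, its $M$-invariants have a basis indexed by the weights $(k,0,-k)$ of $\GL_3$ which interlace this highest weight. These are given by $\lambda_3+3\leq k\leq\lambda_2+3$, so $\dim\tau^M=\lambda_2-\lambda_3+1$.

The section $r(X_0)$ is the determinant of $\fs\to\fn^*$. It is non-zero, by \eqref{eq:iso} and by the analogous fact that $E_2^\perp\cdot E_1^\perp\to\fs^-$ is bijective for general $x$. To see the latter, take $E_2^\perp$ spanned by $a_1^*+b_1^*$ and $a_2^*+b_2^*$, where $a_1^*,a_2^*$ is a basis of $A^*$ and $b_i^*$ spans $B_i^*$, and take $E_1^\perp=E_2^\perp+\C(b_1^*+b_2^*)$. As $Q$ is irreducible, multiplication by $r(X_0)$ is injective. Lemma \ref{lem:branching} now shows that the vectors $\omega(X_0\otimes v)$, for $v\in(V^\lambda)^{\HH_F}$, span $\tau^M$.
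\end{proof}

\subsection{The pairing}

Let $\Pi$ satisfy \textbf{(DS)} and let $\varphi_f\in\Pi_f^U$. Then $\omega\otimes\varphi_f$ is a closed, rapidly decreasing form of degree $10$ with values in $V^\lambda$. By \cite[\S5]{Bor}, it has a class $[\omega_{\varphi_f}]\in H^{10}_c(\Sh_\G(U),V^\lambda_\C)$.

\begin{proposition}\label{prop:pairing}
The period $\cP_F$ is non-zero on $\Pi$ if and only if $F$ is real and $\langle\cZ_{F,v},[\omega_{\varphi_f}]\rangle\neq0$ for some $U$, $v$ and $\varphi_f$.
\end{proposition}

\begin{proof}
Let $F$ be real. The class $[\omega_{\varphi_f}]$ has a compactly supported representative which differs from $\omega\otimes\varphi_f$ by the differential of a rapidly decreasing form. That differential has integral zero over $\Sh_{\HH_F}$. So, as in \cite[\S4.3]{CLR}, the pairing is the integral over $\Sh_{\HH_F}$ of $\omega\otimes\varphi_f$ contracted with $v$. This means that
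\[
\langle\cZ_{F,v},[\omega_{\varphi_f}]\rangle=c_U\cdot\cP_F\big(\omega(X_0\otimes v)\otimes\varphi_f\big)
\]
for a constant $c_U\neq0$, which gives one implication.

Conversely, let $F$ be arbitrary and suppose that $\cP_F\neq0$ on $\Pi$. For some $\varphi_f$, the continuous form $\ell=\cP_F(\,\cdot\otimes\varphi_f)$ on $\Pi_\infty$ is non-zero. It is invariant under $\HH_F(\R)$, which exchanges the two summands of $\Pi_\infty$, so it is non-zero on $D$. We conclude by Theorem \ref{thm:local}, noting that $(V^\lambda)^{\HH_F}$ is spanned by rational vectors.
\end{proof}

\section{Fourier coefficients of cusp forms on $\Sp_6$}\label{sec:fourier}

In this section we prove Theorem \ref{intro3}. We work with smooth automorphic forms.

\subsection{Fourier coefficients of type $(4\,2)$}

Let $N=\{n(b)\}$ be the unipotent radical of the Siegel parabolic of $\Sp_6$, and let $m(a)$, for $a\in\GL_3$, be the elements of its Levi subgroup. We regard symmetric matrices as quadratic forms and write $T[a]={}^taTa$. A form is isotropic if it has a non-trivial zero, so singular forms are isotropic. For a rational symmetric matrix $T$ of size $3$, put
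\[
\varphi_T(g)=\int_{[N]}\varphi(n(b)g)\,\psi(-\mathrm{tr}\,Tb)\,db.
\]
For $c$ a row vector of length two, let $a(c)=\left(\begin{smallmatrix}1&c\\0&1_2\end{smallmatrix}\right)$. If $T'$ is a binary form and $z\in\Q^2$, put
\begin{equation}\label{eq:42}
\varphi_{T',z}(g)=\int_{(\Q\backslash\A)^2}\varphi_{\diag(0,T')}\big(m(a(c))g\big)\,\psi(-cz)\,dc.
\end{equation}
When $\det T'\neq0$ and $T'[z]\neq0$, these are the Fourier coefficients attached to the nilpotent orbits with partition $(4\,2)$.

\begin{theorem}\label{thm:fourier}
Let $\pi$ be a cuspidal automorphic representation of $\Sp_6(\A)$ such that every $\pi_p$ is generic. Assume that $\pi_\infty$ is a discrete series which is not generic, holomorphic or antiholomorphic. Then $\varphi_{T',z}\neq0$ for some $\varphi\in\pi$ and some $(T',z)$ with $\det T'\neq0$ and $T'[z]\neq0$.
\end{theorem}

We fix such a $\pi$ until the end of the section.

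\subsection{Two lemmas}

\begin{lemma}\label{lem:localiso}
For each place $v$, there is a Schwartz function $f_v$ on $N(\Q_v)$ such that $\pi_v(f_v)\neq0$ and such that the Fourier transform of $f_v$ is supported on forms which are isotropic over $\Q_v$.
\end{lemma}

\begin{proof}
Let $v=p$. A principal nilpotent element of the Levi subalgebra $\mathfrak{gl}_2\times\mathfrak{sp}_2$ lies in the closure of the orbit of a principal nilpotent element of $\mathfrak{sp}_6$ under the diagonal torus. By \cite[Theorem A]{GGS1}, the generic representation $\pi_p$ therefore has a generalized Whittaker model for such an element. Its partition is $(2^3)$ and it lies in a proper Levi subalgebra. So the model is a twisted Jacquet module along $N$ for a non-degenerate isotropic form $T$. We take for $\widehat f_p$ the characteristic function of a small neighbourhood of $T$.

Let $v=\infty$. It is enough to show that the spectral measure of $N(\R)$ on $\pi_\infty$ charges the open set of indefinite forms. Suppose that it does not. By the Howe--Moore theorem, each hyperplane $T_{ii}=0$ has measure zero. So the spectral projection onto $\{T_{ii}>0\}$ does not depend on $i$. It commutes with the centralizers of the three long root subgroups of $N$, and these generate $\Sp_6(\R)$. Hence it is $0$ or $1$. This means that all the conjugates of a long root vector act with spectrum on the same half of the imaginary axis. A generator of the centre of the Lie algebra of $\mathrm U(3)$ is a sum of six of these conjugates. It follows that $\pi_\infty$ is holomorphic or antiholomorphic, which we have excluded.
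\end{proof}

For $n\neq0$, write $\psi_n(x)=\psi(nx)$.

\begin{lemma}\label{lem:SL2}
Let $T_0$ be an anisotropic binary form over $\Q$, and let $\rho$ be a cuspidal automorphic representation of $\SL_2(\A)$ which is globally $\psi_{n_1}$-generic. Suppose that each $\rho_v$ is $\psi_{n_v}$-generic for some $n_v\in\Q_v^\times$ represented by $-T_0$, with $n_v=n_1$ for almost all $v$. Then $\rho$ is globally $\psi_n$-generic for some $n\in\Q^\times$ represented by $-T_0$.
\end{lemma}

\begin{proof}
We use the description of $L$-packets in \cite{LL}. Choose a cuspidal representation $\widetilde\rho$ of $\GL_2(\A)$ whose restriction contains $\rho$. Let $X_v$ be the group of characters $\chi$ with $\widetilde\rho_v\otimes\chi\simeq\widetilde\rho_v$, and let $\Delta_v\subset\Q_v^\times$ be their common kernel. Then $\Delta_v$ is the stabilizer of $\rho_v$ under conjugation by the matrices $\diag(a,1)$, and $\rho_v$ is $\psi_n$-generic if and only if $n/n_1\in\Delta_v$. If $n\in\Q^\times$ and $n/n_1\in\Delta_v$ for all $v$, then multiplicity one for $\SL_2$ \cite{Ram1} shows that $\rho$ is globally $\psi_n$-generic.

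Write $-T_0=s\cdot\mathrm N_{k/\Q}$ with $k$ a quadratic field, and let $\eta$ be the quadratic character attached to $k$. Choose an idele $(t_v)$ of $k$ with $s\,\mathrm N(t_v)=n_v$. Let $\Xi\subset\A_k^\times$ be the open subgroup of ideles whose norm lies in $\Delta_v$ at every place. It suffices to show that $(t_v)\in k^\times\Xi$.

Let $\chi$ be a character of $\A_k^\times/k^\times\Xi$. It is trivial on the ideles of norm one, so $\chi=\chi_0\circ\mathrm N$ for a Hecke character $\chi_0$ of $\Q$. Each $\chi_{0,v}$ is trivial on $\Delta_v\cap\mathrm N(k_v^\times)$, and hence lies in $X_v\cup\eta_vX_v$. So $\widetilde\rho$ and $\widetilde\rho\otimes\chi_0$ have the same base change to $k$. By the description of the fibres of base change \cite{Lan}, we may replace $\chi_0$ by $\chi_0\eta$ if necessary and assume that $\widetilde\rho\otimes\chi_0\simeq\widetilde\rho$. Then
\[
\chi((t_v))=\prod_v\chi_{0,v}(n_v/s)=\prod_v\chi_{0,v}(n_1/s)=1.\qedhere
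\]
\end{proof}

\subsection{Existence of an isotropic Fourier coefficient}

\begin{proposition}\label{prop:iso}
We have $\varphi_T\neq0$ for some $\varphi\in\pi$ and some $T$ which is isotropic over $\Q$.
\end{proposition}

\begin{proof}
Suppose that $\varphi_T=0$ for all $\varphi\in\pi$ and all isotropic $T$. Let $\Sigma\supset\{2,\infty\}$ be a finite set of places outside which $\pi$ is spherical, and let $\mathcal O$ be the ring of $\Sigma$-integers. Let $\pi^\flat$ be the span of the vectors $\prod_{v\in\Sigma}\pi_v(f_v)\varphi$, where $\varphi$ is spherical outside $\Sigma$ and each $\widehat f_v$ is supported on isotropic forms. By Lemma \ref{lem:localiso} this space is non-zero. It is stable under $m(\GL_3(\Q_v))$ for $v\in\Sigma$.

Let $\cT$ be the set of $T$ such that $\varphi_T(1)\neq0$ for some $\varphi\in\pi^\flat$. Its elements have entries in $\mathcal O$, are isotropic at every $v\in\Sigma$, and are anisotropic over $\Q$. Any $a\in\GL_3(\A^\Sigma)$ lies in $\gamma\prod_{p\notin\Sigma}\GL_3(\Z_p)$ for some $\gamma\in\GL_3(\Q)$, and then
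\begin{equation}\label{eq:move}
\varphi\in\pi^\flat,\quad\varphi_T(m(a))\neq0\quad\Longrightarrow\quad T[\gamma]\in\cT.
\end{equation}
In particular $\cT$ is stable under $\GL_3(\mathcal O)$. It is non-empty, by weak approximation and the Iwasawa decomposition. The first two steps below are similar in spirit to results on primitive Fourier coefficients of holomorphic forms, such as \cite{Yam}.

\emph{Step 1.} Let $T\in\cT$, let $T_0$ be its upper left block of size two, and let $\Sigma'$ be the finite set of primes $p\notin\Sigma$ dividing $\det T_0$. Choose $u_p\in\F_p^\times$ for $p\in\Sigma'$. We claim that some element of $\cT$ contains $T_0$ as a subform modulo every $p\notin\Sigma$, and represents $u_p$ modulo every $p\in\Sigma'$.

Let $J$ be the Jacobi group generated by the $\SL_2$ of the third coordinate and the unipotent radical of the standard parabolic with Levi $\GL_2\times\SL_2$. Its centre is the group of symmetric matrices of size two. For $\varphi\in\pi$, let $\varphi^{T_0}$ be the restriction to $J(\A)$ of the $T_0$-th Fourier coefficient along this centre. It is a function on $[J]$, equal to the sum of the $\varphi_{T_1}$ over the $T_1$ with upper left block $T_0$.

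If $\varphi^{T_0}$ is fixed by $\SL_2(\Q_p)$, then it is zero. Indeed, on $J(\A^p)$ it is then a sum of $\varphi_{T_1}$ with $(T_1)_{33}=0$, and these vanish. Moreover $J(\A^p)$ has dense image in $[J]$.

Let $e_p$ be the projection onto the space where the matrices $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)\in\SL_2(\Q_p)$, with $b\in p^{-1}\Z_p$, act by $\psi(u_pb)$. We show that $e_p$ does not kill a non-zero $\varphi^{T_0}$ which is fixed by $\SL_2(\Z_p)$. These matrices lie in a neighbouring maximal compact subgroup, under which $\varphi^{T_0}$ generates a quotient of the permutation representation $\mathbf 1\oplus\mathrm{St}$ of $\SL_2(\F_p)$ on $\mathbf P^1(\F_p)$. The quotient contains $\mathrm{St}$, for otherwise $\varphi^{T_0}$ would be fixed by $\SL_2(\Q_p)$. The vector $\varphi^{T_0}$ is the image of a point in the free orbit of the upper unipotent group. So its component under each non-trivial character of that group is non-zero.

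Choose $\varphi\in\pi^\flat$ with $\varphi_T(1)\neq0$. Applying the $e_p$ one after the other, we get $\prod_{p\in\Sigma'}e_p\,\varphi^{T_0}\neq0$. By weak approximation this function is non-zero on $J(\A^{\Sigma\cup\Sigma'})$. By the Iwasawa decomposition, $\varphi_{T_1}(m(a))\neq0$ for some $m(a)\in J(\A^{\Sigma\cup\Sigma'})$ and some $T_1$ with upper left block $T_0$ and with $(T_1)_{33}\equiv u_p$ for all $p\in\Sigma'$. The matrix $a$ fixes the first two basis vectors, so the claim follows from \eqref{eq:move}.

\emph{Step 2.} We find $T\in\cT$ of rank at least two modulo every $p\notin\Sigma$. Step 1 gives an element of $\cT$ which is non-zero modulo every such $p$. After a change of basis in $\GL_3(\mathcal O)$, the same is true of its block $T_0$: keep the first basis vector, and prescribe the second one modulo the primes dividing the entry $T_{11}$. For $p\in\Sigma'$, the form $T_0$ now has rank one modulo $p$, so it represents a single square class. Apply Step 1 again with $u_p$ in the other class. A form over $\F_p$ which represents both square classes has rank at least two.

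\emph{Step 3.} Take $T$ as in Step 2 and $\varphi\in\pi^\flat$ with $\varphi_T(1)\neq0$. Let $\Sigma''$ be the finite set of places where $T$ is anisotropic. It is disjoint from $\Sigma$. After a change of basis, the block $T_0$ is unimodular at the primes of $\Sigma''$. For $x\in\A^2$ put $a_x=\left(\begin{smallmatrix}1_2&x\\0&1\end{smallmatrix}\right)$. We have $T=\diag(T_0,n_1)[a_{x_0}]$ for some $n_1\in\Q^\times$ and some $x_0\in\Q^2$ integral at $\Sigma''$.

For $\varphi'\in\pi$ and a Schwartz function $f$ on $\A^2$, consider the Fourier--Jacobi coefficient $\mathrm{FJ}(\varphi',f)$ of index $T_0$ \cite{Ike}. It is a smooth rapidly decreasing function on $[\SL_2]$, and its $n$-th Fourier coefficient is
\[
h\longmapsto\int_{\A^2}\varphi'_{\diag(T_0,n)}(m(a_x)h)\,\overline{\omega_{T_0}(h)f(x)}\,dx,
\]
where $\omega_{T_0}$ is the Weil representation. By assumption, this coefficient vanishes when $n=0$ and when $n$ is represented by $-T_0$. So the functions $\mathrm{FJ}(\varphi',f)$ span an invariant space of cusp forms, and the same coefficients vanish on every irreducible summand of its closure.

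The function $x\mapsto\varphi_{\diag(T_0,n_1)}(m(a_x))$ is non-zero at $x_0$. For $p\in\Sigma''$ it is invariant under $\Z_p^2$. So we can choose $f$, equal to the characteristic function of $\Z_p^2$ at each $p\in\Sigma''$, such that $\mathrm{FJ}(\varphi,f)$ has a non-zero $n_1$-th coefficient. This function is fixed by $\SL_2(\Z_p)$ for $p\in\Sigma''$. Hence some irreducible summand $\rho$ is globally $\psi_{n_1}$-generic and spherical at $\Sigma''$.

We apply Lemma \ref{lem:SL2}. For $v\notin\Sigma''$, the form $T$ is isotropic, so $-T_0$ represents $n_v=n_1$. For $p\in\Sigma''$, the spherical representation $\rho_p$ is $\psi_1$-generic, and the unimodular form $-T_0$ represents $n_p=1$. So $\rho$ has a non-zero $n$-th coefficient for some $n$ represented by $-T_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourier}]
Say that a rational nilpotent orbit occurs if the associated Fourier coefficient is non-zero on $\pi$. We use two results of Gomez, Gourevitch and Sahi. First, since $\pi$ is cuspidal, an occurring orbit of maximal dimension does not meet any proper Levi subalgebra defined over $\Q$ \cite[\S8]{GGS2}. Second, if the degenerate coefficient attached to a Whittaker pair $(H,e)$ is non-zero, then the orbit of $e$ occurs \cite[Theorem C]{GGS1}.

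The partition $(6)$ does not occur, because $\pi_\infty$ is not generic. Suppose that $(4\,2)$ does not occur. The next partitions by dimension are $(3^2)$ and $(4\,1^2)$. All their rational orbits meet proper Levi subalgebras, so they do not occur. For the same reason, an occurring orbit of type $(2^3)$ meets no proper Levi subalgebra, and so corresponds to an anisotropic form.

The matrix $T$ of Proposition \ref{prop:iso} is therefore singular. We may assume that $T=\diag(0,T')$, and $T'\neq0$ by cuspidality. Expand $\varphi_T$ along the elements $m(a(c))$. The constant term vanishes by cuspidality along the Klingen parabolic, so $\varphi_{T',z}\neq0$ for some $z\neq0$. This is the degenerate coefficient of a pair $(H,e)$, where $H$ has eigenvalues $\pm3,\pm1,\pm1$ and $e$ has rank $2+\mathrm{rk}\,T'\geq3$. So the orbit of $e$ occurs, and its partition can only be $(2^3)$. But $H$ is not a neutral element for this partition. Its difference with a suitable neutral element is a non-zero split semisimple element commuting with $e$. So $e$ lies in a proper Levi subalgebra, a contradiction.
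\end{proof}

\section{Theta lifts and triality}\label{sec:theta}

We now connect the Fourier coefficients of the previous section with the periods $\cP_F$.

\subsection{The theta correspondences}\label{ss:facts}

Let $V_{2m}$ be the split quadratic space of dimension $2m$, with groups $\OO_{2m}$, $\SO_{2m}$ and $\PGSO_{2m}$. We write $\theta_\Phi$ for the theta kernel attached to a Schwartz function $\Phi$. For $\Pi$ cuspidal on $\PGSp_8$, the similitude lift $\Theta_{2m}(\Pi)$ is the space of functions on $[\PGSO_{2m}]$ spanned by
\[
h\longmapsto\int_{[\Sp_8]}\theta_\Phi(gg_h,h)\,\overline{\varphi(gg_h)}\,dg\qquad(\varphi\in\Pi),
\]
where $g_h\in\G(\A)$ has the same similitude as $h$. For $\sigma'$ cuspidal on $\PGSO_8$, we let $\theta_{2n}(\sigma')$ be the space of functions on $[\Sp_{2n}]$ spanned by
\[
g\longmapsto\int_{[\SO_8]}\theta_\Phi(g,h)\,\overline{f(h)}\,dh\qquad(f\in\sigma').
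\]
We need the following standard facts.
\begin{itemize}
\item[(T1)] The first non-zero lift in a tower is cuspidal, and all the later ones are non-zero \cite{Ral}.
\item[(T2)] At almost all primes, the Satake parameters of $\Pi$ and of a cuspidal summand of $\Theta_8(\Pi)$ or $\Theta_{10}(\Pi)$ are related by the inclusions $\Spin_8\subset\Spin_9\subset\Spin_{10}$. Those of $\sigma'$ and of a cuspidal summand of $\theta_6(\sigma')$ are related by $\SO_7\subset\SO_8$. If $\Theta_6(\Pi)\neq0$, resp.\ $\theta_4(\sigma')\neq0$, then the parameter of $\Pi_p$, resp.\ $\sigma'_p$, has the eigenvalue $p$ in the standard representation. See \cite[\S3]{CG} and \cite[Appendix A]{GT2}.
\item[(T3)] Consider the pairs $(\Sp_8,\OO_8)$ and $(\OO_8,\Sp_6)$ over $\Q_p$. An irreducible representation of the second group which corresponds to a generic representation of the first is generic. Every generic representation of $\Sp_8(\Q_p)$ has a non-zero lift to $\OO_{10}(\Q_p)$. See \cite[\S2]{GRS} and \cite{GZ}.
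\item[(T4)] The discrete series of $\Sp_{2n}(\R)$ with parameter $(a_1,\dots,a_k,-b_l,\dots,-b_1)$, where $a_i,b_j>0$, corresponds to discrete series of $\OO(2k,2l)$, $\OO(2k+2,2l)$ and $\OO(2k,2l+2)$ with respective parameters $(a;b)$, $(a,0;b)$ and $(a;b,0)$. See \cite{Moe} and \cite[Theorem 15]{Paul}.
\end{itemize}

\subsection{Shalika periods}

Let $I\subset V_8$ be a maximal isotropic subspace. The unipotent radical $N_I$ of its stabilizer is $\bigwedge^2I$. A symplectic form $b$ on $I$ gives a character $\psi_b$ of $[N_I]$, whose stabilizer in the Levi subgroup of $\PGSO_8$ is $\PGSp(I,b)$. This group contains $\GL_{2,F}^*/\G_m$. We put
\[
\mathrm{Sha}_F(f)=\int_{[\GL_{2,F}^*/\G_m]}\int_{[N_I]}f(nh)\,\psi_b(n)^{-1}\,dn\,dh.
\]
The next computation is of the same kind as those of \cite{GT1}.

\begin{lemma}\label{lem:shalika}
$\mathrm{Sha}_F$ is non-zero on $\Theta_8(\Pi)$ if and only if $\cP_F$ is non-zero on $\Pi$.
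\end{lemma}

\begin{proof}
Realize the Weil representation on the Schwartz functions on $\Hom(I,W)(\A)$. The group $N_I$ acts at a point $j$ by the character attached to the pullback by $j$ of the form of $W$. So the integral over $[N_I]$ retains only the isometries $(I,b)\to W$. These form a single closed orbit $\Sp_4\backslash\Sp_8$. Let $j_0$ be a rational point of it.

For $h\in\GL_{2,F}^*(\A)$, choose $g_h$ acting as $h$ on $j_0(I)$. Then $(g_h,h)$ fixes $j_0$. The normalizing power of $|\nu(h)|$ in the action of $(g_h,h)$ is trivial, since the central character is. Therefore the period of the lift of $\varphi$ is
\[
\int_{\Sp_4(\A)\backslash\Sp_8(\A)}\Phi(g^{-1}j_0)\,\overline{\cP_F(g\cdot\varphi)}\,dg,
\]
where $\HH_F$ is embedded by means of $W=j_0(I)^\perp\oplus j_0(I)$. The unfolding is justified because $\varphi$ is bounded. As the orbit is closed, every smooth compactly supported function on its adelic points is the restriction of some $\Phi$.
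\end{proof}

\subsection{Bessel periods}

Write $V_8=\Q e\oplus V_6\oplus\Q e'$ with $e,e'$ isotropic. The unipotent radical $N_e$ of the stabilizer of $\Q e$ is isomorphic to $V_6$. An anisotropic vector $w\in V_6$ gives a character $\psi_w$ of $[N_e]$. Its stabilizer in the Levi subgroup of $\PGSO_8$ is $\SO(w^\perp)\simeq\PGSp_4$, where $w^\perp$ is taken in $V_6$. For a non-degenerate hyperplane $R\subset w^\perp$, put
\[
\mathrm{Bes}_{w,R}(f)=\int_{[\SO(R)]}\int_{[N_e]}f(nh)\,\psi_w(n)^{-1}\,dn\,dh.
\]

\begin{lemma}\label{lem:bessel}
Let $\sigma'$ be a cuspidal automorphic representation of $\PGSO_8(\A)$. Then $\theta_6(\sigma')$ has a non-zero Fourier coefficient of type $(4\,2)$ if and only if some $\mathrm{Bes}_{w,R}$ is non-zero on $\sigma'$.
\end{lemma}

\begin{proof}
We compute \eqref{eq:42} in the Schr\"odinger model on $V_8^3$. The integral over $[N]$ retains the triples $(x_1,x_2,x_3)$ with Gram matrix $\diag(0,T')$. The element $m(a(c))$ sends such a triple to $(x_1,x_2+c_1x_1,x_3+c_2x_1)$. So the triples with $x_1=0$ contribute nothing, since $z\neq0$.

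The other triples form one orbit under $\SO_8(\Q)$. It contains a point $x_0=(e,w_2,w_3)$ with $w_2,w_3\in V_6$. Let $R$ be the orthogonal complement of $w_2,w_3$ in $V_6$ and let $w=z_1w_2+z_2w_3$, a vector of norm $T'[z]\neq0$. The stabilizer of $x_0$ is $\SO(R)\ltimes R$, with $R\subset N_e$. The quotient $N_e/R$ moves $x_0$ exactly as the elements $m(a(c))$ do, and $\psi(cz)$ becomes $\psi_{w}^{\pm1}$. Replacing $w$ by $-w$ if necessary, we find that the coefficient of the lift of $f$ is
\[
\int_{(\SO(R)\ltimes R)(\A)\backslash\SO_8(\A)}\Phi(h^{-1}x_0)\,\overline{\mathrm{Bes}_{w,R}(h\cdot f)}\,dh.
\]
This gives one implication. Conversely, every pair $(w,R)$ arises from some $(T',z)$. Suppose that the integral vanishes for all $\Phi$. By dominated convergence, it still vanishes when we require $x_1$ to be primitive at almost all primes. The orbit is closed in $\{x_1\neq0\}$, so we obtain in this way every smooth compactly supported function on its adelic points. Hence $\mathrm{Bes}_{w,R}$ is zero on $\sigma'$.
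\end{proof}

\subsection{Triality}\label{ss:triality}

The three outer nodes of the Dynkin diagram of $\PGSO_8$ correspond to the stabilizer of $\Q e$ and to the stabilizers of maximal isotropic subspaces $I^+$, $I^-$ in the two families. The same nodes index the representations $\Std$, $\Spin^+$ and $\Spin^-$ of the dual group. Choose automorphisms $t_\pm$ of $\PGSO_8$ over $\Q$ which carry the stabilizer of $\Q e$, with its Levi subgroup, onto that of $I^\pm$. For a cuspidal representation $\sigma$, put $\sigma^\pm=\{f\circ t_\pm:f\in\sigma\}$. Then
\begin{equation}\label{eq:triality}
L^S(s,\sigma^\pm,\Std)=L^S(s,\sigma,\Spin^\pm).
\end{equation}

\begin{lemma}\label{lem:triality}
Some $\mathrm{Bes}_{w,R}$ is non-zero on $\sigma^\pm$ if and only if some $\mathrm{Sha}_F$, taken with respect to $I^\pm$, is non-zero on $\sigma$.
\end{lemma}

\begin{proof}
The automorphism $t_\pm$ maps $N_e$ onto $N_{I^\pm}$. It matches the open orbits of the Levi subgroups on the characters, which consist of the $\psi_w$ and of the $\psi_b$. So it maps $\SO(w^\perp)$ onto $\PGSp(I^\pm,b)$. By \S\ref{ss:groups}, it matches the subgroups $\SO(R)$ with the rational conjugates of the subgroups $\GL_{2,F}^*/\G_m$.
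\end{proof}

\section{The cycle class and the pole of the Spin $L$-function}\label{sec:end}

We can now prove the results stated in the introduction. In this section $\Pi$ satisfies \textbf{(DS)} and \textbf{(Gen)}. Enlarging $S$ does not change the order of $L^S(s,\Pi,\Spin)$ at $s=1$, and we do so freely.

\subsection{The lift to $\PGSO_8$}

\begin{proposition}\label{prop:E6}
If $\Theta_8(\Pi)=0$, then $L^S(s,\Pi,\Spin)$ is meromorphic and has no pole at $s=1$.
\end{proposition}

\begin{proof}
Let $\Pi_0$ be an irreducible summand of the space of restrictions to $\Sp_8(\A)$ of the forms in $\Pi$. Its lifts to $\OO_{2m}$ vanish for $m\leq4$. Its local components all have non-zero lifts to $\OO_{10}$. At the finite places this is (T3). At infinity the lift to $\OO(4,4)$ is already non-zero, by (T4).

In this situation, \cite[Theorems 1.2(ii) and 1.3(ii)]{GQT} say that the complete standard $L$-function of $\Pi_0$ is holomorphic at $s=1$, and that the lift to $\OO_{10}$ is non-zero if its value there is non-zero. We are in the case $m=d(n)+1$ of that paper. The local factors have no zeros, so the value is non-zero by Lemma \ref{lem:nonzero}. Hence $\Theta_{10}(\Pi)$ is non-zero and cuspidal. Let $\sigma_{10}$ be an irreducible summand. By (T2), both half-spin $L$-functions of $\sigma_{10}$ are equal to $L^S(s,\Pi,\Spin)$.

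The split adjoint group $E_6$ has a maximal parabolic whose Levi subgroup has adjoint quotient $\PGSO_{10}$. Pull back $\sigma_{10}$ to this Levi subgroup and consider the global intertwining operator $M(s)$. The parabolic is not conjugate to its opposite, so $M(s)$ is holomorphic for $\mathrm{Re}(s)>0$ by a theorem of Langlands \cite[Proposition 2.1]{Kim}. On sections which are spherical outside $S$, the operator $M(s)$ is the product of
\[
\frac{L^S(s,\Pi,\Spin)}{L^S(s+1,\Pi,\Spin)}
\]
and of the local operators at the places of $S$. This gives the meromorphic continuation. A local operator does not vanish identically at any value of $s$, as one sees on sections supported in the open cell. So the quotient above is holomorphic at $s=1$. Its denominator converges absolutely there, because $\Pi$ is tempered outside $S$.
\end{proof}

Suppose now that $\Theta_8(\Pi)\neq0$. By (T2) and temperedness we have $\Theta_6(\Pi)=0$, so $\Theta_8(\Pi)$ is cuspidal. Let $\sigma$ be any irreducible summand. It is tempered at almost all primes, and by (T2) and \eqref{eq:triality} we have
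\begin{equation}\label{eq:factor}
L^S(s,\Pi,\Spin)=L^S(s,\sigma^+,\Std)\,L^S(s,\sigma^-,\Std).
\end{equation}
For the same reason as above, $\theta_6(\sigma^\pm)$ is cuspidal or zero.

\begin{lemma}\label{lem:pi}
Every irreducible summand $\pi$ of $\theta_6(\sigma^\pm)$ satisfies the hypotheses of Theorem \ref{thm:fourier}.
\end{lemma}

\begin{proof}
By (T3), each $\sigma_p$ is generic. Hence so is $\sigma_p^\pm$, and so is $\pi_p$ by (T3) again.

By (T4), the restriction of $\sigma_\infty$ to the identity component of $\SO(4,4)$ is a sum of discrete series with parameters $(y_1,\pm y_4;y_2,\pm y_3)$, up to the exchange of the two factors. In their Weyl chambers, the middle simple root is compact and the three outer ones are not. This condition is preserved by all automorphisms of $\mathfrak{so}(4,4)$. So the constituents of $\sigma^\pm_\infty$ are discrete series with parameters $(x_1,\pm x_4;x_2,\pm x_3)$, up to the same exchange, where $x_1>x_2>x_3>x_4\geq0$. One of them has a non-zero lift to $\Sp_6(\R)$, so the correspondence of infinitesimal characters gives $x_4=0$.

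Such a discrete series is contained in exactly two irreducible representations of $\OO(4,4)$, which differ by the determinant. By (T4), one of them corresponds to the discrete series of $\Sp_6(\R)$ with parameter $(x_1,-x_3,-x_2)$ or to its contragredient. By the conservation relation \cite{SZ}, the ranks at which the two representations first occur add up to $8$. So the other one does not lift to $\Sp_6(\R)$. Thus $\pi_\infty$ is this discrete series or its contragredient. It is not holomorphic or antiholomorphic. It is not generic either, because its chamber has a compact simple root.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\lambda$ satisfy \eqref{eq:weight}, and let $\Pi$ be a cuspidal automorphic representation of $\PGSp_8(\A)$ satisfying \textbf{(DS)} and \textbf{(Gen)}. Then $L^S(s,\Pi,\Spin)$ is meromorphic, and the following are equivalent.
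\begin{enumerate}
\item $L^S(s,\Pi,\Spin)$ has a pole at $s=1$.
\item $\cP_F$ is non-zero on $\Pi$ for some quadratic \'etale algebra $F$.
\item $\langle\cZ_{F,v},[\omega_{\varphi_f}]\rangle\neq0$ for some real $F$, some level $U$, some $v\in(V^\lambda)^{\HH_F}$ and some $\varphi_f\in\Pi_f^U$.
\end{enumerate}
\end{theorem}

\begin{proof}
The meromorphic continuation follows from Proposition \ref{prop:E6}, or from \eqref{eq:factor} and Lemma \ref{lem:nonzero}. Conditions (2) and (3) are equivalent by Proposition \ref{prop:pairing}.

Assume (1). By Proposition \ref{prop:E6}, we have $\Theta_8(\Pi)\neq0$. Let $\sigma$ be an irreducible summand. By \eqref{eq:factor}, $L^S(s,\sigma',\Std)$ has a pole at $s=1$ for some $\sigma'\in\{\sigma^+,\sigma^-\}$. Choose a cuspidal representation of $\OO_8(\A)$ whose forms restrict, on $\SO_8(\A)$, to sums of forms in $\sigma'$ and of their conjugates by a rational reflection. By \cite[Theorem 1.1]{GJS}, the pole implies that its twist by some automorphic sign character has a non-zero theta lift to $\Sp_6$. An integral over $[\OO_8]$ is an average of integrals over $[\SO_8]$, and the reflection can be absorbed in $\Phi$. So $\theta_6(\sigma')\neq0$.

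By Lemma \ref{lem:pi} and Theorem \ref{thm:fourier}, $\theta_6(\sigma')$ has a non-zero Fourier coefficient of type $(4\,2)$. By Lemma \ref{lem:bessel}, some $\mathrm{Bes}_{w,R}$ is non-zero on $\sigma'$. By Lemma \ref{lem:triality}, some $\mathrm{Sha}_F$ is non-zero on $\sigma$. Lemma \ref{lem:shalika} now gives (2).

Assume (2). The same three lemmas, read in the other direction, give a summand $\sigma$ of $\Theta_8(\Pi)$ and a representation $\sigma'\in\{\sigma^+,\sigma^-\}$ with $\theta_6(\sigma')\neq0$. If $\pi$ is an irreducible summand of $\theta_6(\sigma')$, then (T2) gives
\[
L^S(s,\sigma',\Std)=\zeta^S(s)\,L^S(s,\pi,\Std).
\]
By Lemma \ref{lem:nonzero}, neither $L^S(s,\pi,\Std)$ nor the other factor of \eqref{eq:factor} vanishes at $s=1$. This proves (1).
\end{proof}

Let $\mathcal A$ be the $\C[\G(\A_f)]$-submodule of $\varinjlim_UH^{10}(\Sh_\G(U),V^\lambda_\C(5))$ generated by the classes $\cZ_{F,v}$. It is spanned by classes of algebraic cycles defined over $\Q$. Let $m(\Pi)$ be the multiplicity of $\Pi$ in the space of cusp forms.

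\begin{corollary}\label{cor:mult}
If $L^S(s,\Pi,\Spin)$ has a pole at $s=1$, then
\[
\dim\Hom_{\G(\A_f)}(\mathcal A,\Pi_f^\vee)\geq m(\Pi).
\]
\end{corollary}

\begin{proof}
By Poincar\'e duality, each homomorphism from $\Pi$ to the space of cusp forms defines an equivariant map $\mathcal A\to\Pi_f^\vee$. This assignment is linear. It is injective, by Theorem \ref{thm:main} applied to the image of a non-zero homomorphism.
\end{proof}

\end{document}
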